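\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\T}{\mathbb T}
\newcommand{\bbS}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathbf d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\sfb}{\mathsf b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\dist}{dist}

\title{Corner Formation for Patches in 2D Inertial Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider patch solutions of the two-fluid model of collisionless magnetic reconnection in the plane. The model is globally well posed for bounded, integrable data, and its velocities are as regular as in the Euler equations. We prove that the global regularity theorem for vortex patches nevertheless fails for it. We construct two disjoint patches with $C^\infty$ boundaries, one of which develops a corner in finite time. The flow velocity and the magnetic field then cease to be Lipschitz. We also prove that an open set of smooth disjoint patches leaves $C^{1,\gamma}$ in finite time, for every $\gamma>1/2$.
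\end{abstract}

\maketitle

\section{Introduction}

Whether a smooth interface in an ideal fluid can become singular is a basic question of fluid dynamics. For vortex patches of the two-dimensional Euler equations, a singularity was conjectured in \cite{majda} and ruled out in \cite{chemin}, \cite{bc}, \cite{serfati}. Euler patches can lose regularity instantaneously from borderline classes such as $C^2$ or $C^1$ \cite{kl}, \cite{c1}, but smooth patches stay smooth. Finite time singularities have been proved for more singular velocity laws, for patches which touch a wall \cite{kryz}, \cite{gp}, \cite{mtxx} or touch each other \cite{jz}.

This paper concerns the same question for a plasma. The model is
\begin{equation}\label{mhd}
\left\{
\begin{aligned}
&\pa_tF+\{\psi,F\}+\{\phi,\omega\}=0,\qquad &&F=\phi-\Delta\phi,\\
&\pa_t\omega+\{\psi,\omega\}+\{\phi,F\}=0,\qquad &&\omega=\Delta\psi,
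\end{aligned}
\right.
\end{equation}
in $\R^2$, with $\{f,g\}=\na^\perp f\cdot\na g$ and $\na^\perp=(-\pa_2,\pa_1)$. The flow velocity is $u=\na^\perp\psi$ and the magnetic field is $B=\na^\perp\phi$. The system describes reconnection caused by electron inertia \cite{spk}, \cite{cafaro}. The scalars $F\pm\omega$ are transported by the two different velocities $u\pm B$, and a patch solution is one in which both scalars are indicator functions.

Constantin and Hu \cite{ch} proved global well-posedness for bounded, integrable data, and showed that the supports of the two scalars can merge. They call \eqref{mhd} the right-handed system. They also introduced a left-handed system, with the opposite sign in the relation between $F$ and $\phi$. For that system, Boubendir, Constantin, Grayer and Hu \cite{bcgh} proved that $C^{1,\gamma}$ and $C^{2,\gamma}$ patches keep their regularity for all time, whether or not they merge. There the two patches interact only through a smoothing operator. In the physical system \eqref{mhd} each patch moves in the full Biot--Savart field of the other, and the regularity problem after merger has remained open.

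We answer it in the negative. In Section \ref{sec:corner} we construct two disjoint $C^\infty$ patches such that one boundary forms a corner in finite time (Theorem \ref{thm:corner}). No wall, force or symmetry is used. To our knowledge, this is the first finite time singularity of smooth, separated patches for a velocity law of Biot--Savart order. We do not claim that the corner is stable. In Section \ref{sec:open} we prove that a weaker singularity is: for an open set of smooth data, the boundary leaves $C^{1,\gamma}$ for all $\gamma>1/2$, and in particular does not have bounded curvature (Theorem \ref{thm:open}).

The mechanism is as follows. The gradient of the velocity which carries one boundary jumps across the other boundary. The tangent at a particle therefore records the time that the particle has spent inside the other patch. Suppose that one particle slides along the other boundary during an interval of time. Then its neighbors on the two sides have residence times which differ by a fixed amount, and a corner forms.

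Sliding requires the initial curve to contain an arc which is determined by the unknown solution. The main difficulty is to show that this arc is $C^\infty$, although the flows are not smooth after merger. We do this by commuting the contour equations with a vector field adapted to the crossing points, in the spirit of the conormal and striated estimates of \cite{bony}, \cite{chemin}.

\section{The active scalar system}

Let $\sigma_\pm=F\pm\omega$, $\U=\na^\perp\Delta^{-1}$ and $\bbS=\U+\na^\perp(1-\Delta)^{-1}$. Then \eqref{mhd} reads
\begin{equation}\label{active}
\pa_t\sigma_\pm+v_\pm\cdot\na\sigma_\pm=0,\qquad
v_+=-\U\sigma_-+\bbS F,\qquad v_-=\U\sigma_+-\bbS F .
\end{equation}
We have $\bbS F=\na^\perp\widetilde G*F$, where $2\pi\widetilde G=\log|x|+K_0(|x|)$ and $K_0$ is the modified Bessel function. The logarithms cancel at the origin, a fact used in \cite{ch}, \cite{bcgh}, and the leading singularity is $|x|^2\log|x|$. Consequently
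\begin{equation}\label{Gt}
|\na^m\widetilde G(x)|\le C_m|x|^{1-m}\quad(m\ge1),\qquad |\na^3\widetilde G(x)|\le C|x|^{-1}.
\end{equation}

By \cite[Theorem 3]{ch}, data in $L^1\cap L^\infty$ give a unique global weak solution of \eqref{active} in this class, with log-Lipschitz velocities. We denote their flows by $X_\pm$. For patch data, $\sigma_\pm=\mathbf 1_{\Omega_\pm(t)}$ with $\Omega_\pm(t)=X_\pm(\Omega_\pm(0),t)$. We put $\Gamma_\pm(t)=\pa\Omega_\pm(t)$.

We collect the facts about $\U$ that we need. Below, $\varphi_\delta$ is a standard mollifier and $\ell(r)=\log(2+1/r)$.

\begin{prop}\label{prop:pot}
Let $\Omega$ be an open set of diameter at most $R$, where $R\ge2$. Let $U=\U\mathbf 1_\Omega$ and $d(x)=\dist(x,\pa\Omega)$.

(a) We have $|U|\le C|\Omega|^{1/2}$, $|\na U|\le C\ell(d/R)$ and $|\na^2U|\le C/d$. The same bounds hold for $\varphi_\delta*U$, uniformly in $\delta$.

(b) Suppose that, in each disc of radius $r$ centered on $\pa\Omega$, the set $\Omega$ is the region on one side of a graph of $C^{1,\gamma}$ norm at most $M$, with $0<\gamma<1$. Then $\|\na U\|_{L^\infty}\le C(r,M,\gamma)\log R$. On each side of $\pa\Omega$, $\na U$ is $C^\gamma$ up to the boundary, with norm at most $C(r,M,\gamma,R)$. Its interior limit minus its exterior limit is $n^\perp\otimes n$, where $n$ is the unit normal.
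\end{prop}

Part (a) follows by integrating the kernel over $|x-y|\ge d$. Where $d\le2\delta$, one places the derivatives on the mollified kernel. Part (b) is classical; see \cite{bc}, \cite{mov}, \cite{gg}.

\section{Corner formation}\label{sec:corner}

\begin{thm}\label{thm:corner}
There exist bounded, simply connected domains $\Omega_\pm(0)$ with $C^\infty$ boundaries and disjoint closures, and times $0<T_1<T_2$, such that the patch solution of \eqref{mhd} has the following properties.
\begin{enumerate}
\item For $0\le t\le T_2$, the curve $\Gamma_-(t)$ is $C^{1,\gamma}$ for every $\gamma<1$. For $0\le t\le T_1$, the curve $\Gamma_+(t)$ is $C^1$.
\item For $T_1<t\le T_2$, the curve $\Gamma_+(t)$ is $C^1$ except at one point, where it has two distinct one-sided tangent lines.
\item For $T_1<t\le T_2$, neither $u(\cdot,t)$ nor $B(\cdot,t)$ is Lipschitz.
\end{enumerate}
\end{thm}

We use a large patch $\Omega_-$ with a small protruding tongue, and a small patch $\Omega_+$ which is swept over the tongue. The upper side of the tongue has a terrace parallel to the drift. We work with mollified velocities, and correct the terrace by a degree argument so that the crossing point follows prescribed labels. We then bound all derivatives of the correction, remove the mollification and compute the tangent.

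\subsection{The initial configuration}\label{sec:config}
Let $\eps>0$ be small and $\nu=\sqrt\eps$. We measure length in units of $\eps^2$ and time in units of $\eps$, and keep the same notation. The velocities become
\begin{equation}\label{scaled}
v_+=-\eps\U\sigma_-+S,\qquad v_-=\eps\U\sigma_+-S,\qquad S=\na^\perp H*F,
\end{equation}
with $H(x)=\eps\widetilde G(\eps^2x)$. Our patches have area at most $C\eps^{-2}$, so \eqref{Gt} gives
\begin{equation}\label{Sbound}
\|S\|_{W^{2,\infty}}\le C\eps .
\end{equation}
The time interval is $[0,10]$.

We fix two smooth, simply connected reference domains. The first satisfies
\[
\Omega_+^*\subset(-15,0)\times(-6,6),\qquad \Omega_+^*\cap\{|x_2|<5\}=(-15,0)\times(-5,5).
\]
We call $\{0\}\times(-5,5)$, and its images under the flow, the \emph{front}. Outside the ball $B_{100}$, the second domain $\Omega_-^*$ coincides with the disc of radius $2/\eps$ whose highest point is $(0,-50)$. In the square $(-20,20)^2$ it is the \emph{tongue}
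\[
\{1<x_1<20,\ f_2(x_1)<x_2<f_1(x_1)\}.
\]
Here $f_1,f_2$ are smooth on $(1,20)$ and independent of $\eps$, and
\[
|f_i|\le3,\qquad f_2'<0\ \text{ on }(1,20),\qquad f_1'>0\ \text{ on }(1,5).
\]
The tongue is joined to the disc outside the square. We do this so that $\pa\Omega_-^*$ has interior and exterior tangent discs of a radius independent of $\eps$.

We parametrize $\pa\Omega_-^*$ by $z^*(\alpha)$, $\alpha\in\T_-$, and $\pa\Omega_+^*$ by $w^*(\beta)$, $\beta\in\T_+$. The speeds are comparable to $1$ and the second derivatives are bounded, uniformly in $\eps$. In suitable local coordinates on the two circles, $z^*(\alpha)=(\alpha,f_i(\alpha))$ on the two graphs over $[\frac32,12]$, and $w^*(\beta)=(0,\beta)$ on the front. Initial curves $z_0,w_0$ are called \emph{admissible} if
\[
\|z_0-z^*\|_{C^{1,1/2}}+\|w_0-w^*\|_{C^1}\le\theta .
\]
We set $z=X_-(z_0,t)$ and $w=X_+(w_0,t)$, and write $\pa$ for the derivative in the label.

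Until Section \ref{sec:high}, constants depend only on the reference shapes, and not on $\theta$, $\eps$ or the parameters $\delta,\lambda$ below. We first take $\theta$ small, and then take $\eps$ small in terms of $\theta$.

For $0<\delta\le\eps$ and $0\le\lambda\le1$, the \emph{regularized system} is obtained by replacing the velocities \eqref{scaled} with
\begin{equation}\label{reg}
(1-\lambda)e_1+\lambda\,\varphi_\delta*v_+\qquad\text{and}\qquad\lambda\,\varphi_\delta*v_- .
\end{equation}
We denote these again by $v_\pm$. The system is an ordinary differential equation for the flows, with kernels whose derivatives are all bounded. Thus $X_\pm$ are smooth in $(x,t)$. For fixed $\delta$, they are locally bounded in every $C^k$, and depend continuously in $C^k_{loc}$ on $\lambda$ and on the data in $L^1$.

\subsection{Estimates through merger}
Let $\mathcal N=\Gamma_-(0)\cup\big([\frac12,19]\times[-4,4]\big)$ and $A_-(\alpha,t)=\na X_-(z_0(\alpha),t)$. Hölder seminorms are denoted by $[\,\cdot\,]_\gamma$.

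\begin{prop}\label{prop:low}
For admissible data, the regularized solution obeys the following bounds on $[0,10]$, for every $\gamma<1$.

(a) $|v_-|\le C\eps$ and $|\na v_+|+|\na X_+-\Id|\le C\nu$ in $\R^2$. In $B_{100}\times[0,10]$ we have $|v_+-e_1|\le C\nu$ and $[v_\pm]_\gamma\le C_\gamma\nu$.

(b) For each $x\in\mathcal N$ we have $|\na X_-(x,t)-\Id|\le C\nu$, and there is $\tau_x$ such that
\begin{equation}\label{distminus}
\dist(X_-(x,t),\Gamma_+(t))\ge c\min(1,|t-\tau_x|).
\end{equation}

(c) $[A_-]_\gamma\le C_\gamma\nu$ on $\T_-\times[0,10]$.
\end{prop}

\begin{proof}
Proposition \ref{prop:pot}(a) and \eqref{Sbound} give $|v_-|\le C\eps$. Hence $\Omega_-(t)$ differs from the large disc by a set of area at most $C/\eps$. The contribution of the disc to $-\eps\U\sigma_-$ has Lipschitz constant $C\eps$, and equals $e_1$ at $(0,-50)$. It follows that $|v_+-e_1|\le C\nu$ in $B_{100}$.

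Consider the largest interval $[0,t^\sharp]\subset[0,10]$ on which $\|z(t)-z^*\|_{C^{1,1/2}}\le2\theta$. On it, Proposition \ref{prop:pot}(b) gives $|\na v_+|\le C\eps\log(1/\eps)\le C\nu$, and so $|\na X_+-\Id|\le C\nu$. In the region $x_1>-1$, $|x_2|<9/2$, the curve $\Gamma_+(t)$ is therefore a graph $x_1=g(x_2,t)$, with $|\pa_2g|\le C\theta$ and $\pa_tg=1+O(\nu)$.

A particle of $X_-$ which starts in $\mathcal N$ either stays at distance at least $1$ from $\Gamma_+$, or stays well inside this region. In the second case, $x_1-g(x_2,t)$ decreases along its path at the rate $1+O(\nu)$. This proves \eqref{distminus}. By Proposition \ref{prop:pot}(a), along such a path
\[
|\na v_-|\le C\nu\,\ell(|t-\tau_x|),\qquad |\na^2v_-|\le\frac{C\nu}{\min(1,|t-\tau_x|)} .
\]
The first bound is integrable in time, which proves (b).

Take two labels $\alpha,\alpha'$ at a small distance $r$, and let $x=z_0(\alpha)$. Their paths stay within $Cr$ of each other. For $|t-\tau_x|\ge C'r$, with $C'$ large, the second bound holds on the segment joining them. For the remaining times we use the first bound on each path. We obtain
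\[
\int_0^{t^\sharp}|\na v_-(z(\alpha,t),t)-\na v_-(z(\alpha',t),t)|\,dt\le C\nu\, r\,\ell(r).
\]
The integral of $|\na v_-|$ along one path, over a time interval of length $r$, has the same bound. This proves (c). Since $\pa z=A_-\pa z_0$, we get $\|z(t)-z_0\|_{C^{1,1/2}}\le C\nu<\theta$. Thus $t^\sharp=10$.

It remains to bound $[v_\pm]_\gamma$. In space, $v_\pm$ are log-Lipschitz with constant $C\nu$. If $|t-t'|=r\le1$, the set $\Omega_\pm(t)\triangle\Omega_\pm(t')$ has area at most $Cr$; for $\Omega_-$ this is because the speed is $O(\eps)$ and the length is $O(1/\eps)$. The set lies within distance $Cr$ of $\Gamma_\pm(t)$, which is locally a Lipschitz graph. The integral of $|x-y|^{-1}$ over it is therefore at most $Cr\ell(r)$, and so $|v_\pm(x,t)-v_\pm(x,t')|\le C\eps r\ell(r)$.
\end{proof}

For $2\le t\le10$, the curves $z^*$ and $w^*+te_1$ meet transversally at exactly two points, $(t,f_i(t))$. The curves $z(t)$ and $w(t)$ are within $C\theta$ of these in $C^1$. Hence they also have exactly two crossings,
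\[
z(a_i(t),t)=w(b_i(t),t),\qquad i=1,2,
\]
and
\begin{equation}\label{chord}
|z(\alpha,t)-w(\beta,t)|\ge c\min\Big\{1,\ \min_i\big(|\alpha-a_i(t)|+|\beta-b_i(t)|\big)\Big\}.
\end{equation}
Differentiating in time, we find at each crossing
\begin{equation}\label{speed}
a_i'\,\pa z-b_i'\,\pa w=v_+-v_- .
\end{equation}
In particular $a_i(t)=t+O(\theta)$ and $b_i(t)=f_i(t)+O(\theta)$ in $C^1([2,10])$.

\subsection{Prescribing the crossing}\label{sec:design}
For Theorem \ref{thm:corner} we choose $f=f_1$ with a terrace:
\[
f'=0\ \text{ on }[5,6],\qquad f'>0\ \text{ on }(1,20)\setminus[5,6],
\]
and $f'(\alpha)=\exp(-1/\dist(\alpha,[5,6]))$ just outside $[5,6]$. Then, for $m\ge2$ and $1<p<\infty$,
\begin{equation}\label{flat}
|f^{(m)}|\le C_{m,p}(f')^{1-1/p}\quad\text{on }[4,7].
\end{equation}
Let $f_\delta(\alpha)=f(\alpha)+\delta\alpha$. Fix $\chi\in C_c^\infty((3,8))$ with $0\le\chi\le1$ and $\chi=1$ on $[4,7]$. We take $w_0=w^*$, and obtain $z_0$ from $z^*$ by replacing $f$ with $f+h$, where $h$ is supported in $[3,8]$.

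\begin{prop}\label{prop:design}
For $\lambda=1$ and each $\delta\in(0,\eps]$ there is $h=h_\delta\in C_c^\infty((3,8))$, with $\|h\|_{C^{1,1/2}}\le C\nu$, such that
\begin{equation}\label{design}
(1-\chi(a_1))\,h(a_1)+\chi(a_1)\big(b_1-f_\delta(a_1)\big)=0\qquad\text{on }[2,10].
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: A compact map.} Let $\mathcal B$ be the closed ball of radius $\theta$ in the space of $C^{1,1/2}$ functions supported in $[3,8]$. Given $\lambda$ and $h\in\mathcal B$, let $X_\pm$ be the corresponding flows. For $\alpha\in[3,8]$, consider the equations
\[
X_-\big((\alpha,f(\alpha)+y),t\big)=X_+\big((0,\beta),t\big),\qquad(1-\chi(\alpha))y+\chi(\alpha)(\beta-f_\delta(\alpha))=0
\]
in the box $|y|,\ |\beta-f(\alpha)|,\ |t-\alpha|\le\frac12$. By Proposition \ref{prop:low}, this is an $O(\nu)$ perturbation in $C^1$ of the affine system
\[
t=\alpha,\qquad\beta-f(\alpha)=y,\qquad(1-\chi)y+\chi(\beta-f(\alpha))=0,
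\]
whose determinant is $\pm1$. It has a unique solution, which is smooth in $\alpha$ and within $C\nu$ of the center of the box. Also $y=0$ wherever $\chi=0$.

The map $\Phi(\lambda,h)=y$ is continuous and compact. Its fixed points are smooth and satisfy \eqref{design}. Moreover $\Phi(0,h)=\delta\alpha\chi$ is a constant map into the interior of $\mathcal B$. By Leray--Schauder degree theory, it suffices to show that every fixed point in $\mathcal B$, for any $\lambda\in[0,1]$, satisfies $\|h\|_{C^{1,1/2}}\le C\nu$.

\smallskip\noindent
\textbf{Step 2: Distance to the other boundary.} Let $h$ be a fixed point. When $a_1\in[4,7]$ we have $b_1=f_\delta(a_1)$. Otherwise $b_1'=f'(a_1)+O(\theta)$ and $f'(a_1)\ge c$. Thus
\begin{equation}\label{mono}
b_1'\simeq f'(a_1)+\delta,\qquad -b_2'\simeq1 .
\end{equation}
We claim that, for $\frac52\le t\le10$ and $\mu=|b_i'(t)|$,
\begin{equation}\label{distplus}
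\dist\big(w(b_i(t),s),\Gamma_-(s)\big)\ge
\begin{cases}
c,&0\le s\le2,\\
c\mu\min(\mu,t-s),&2\le s\le t .
\end{cases}
\end{equation}
For $s\le2$, the particle is within $C\theta$ of $(s,f_i(t))$, which is at a positive distance from the tongue. For $s\ge2$ we use \eqref{chord}. The ranges of $b_1$ and $b_2$ are separated, and each $b_i$ is monotone. Since $f'$ is Lipschitz, \eqref{mono} gives $|b_i'|\ge c\mu$ on $[t-c\mu,t]$. Hence $|b_i(t)-b_i(s)|\ge c\mu\min(\mu,t-s)$, and the claim follows.

\smallskip\noindent
\textbf{Step 3: The a priori bound.} On $[3,8]$ put $\tau=a_1^{-1}$ and $\sfb=b_1\circ\tau$. By Step 1, $|h|+|\sfb-f|\le C\nu$. Let $A_+(\alpha)=\na X_+((0,\sfb(\alpha)),\tau(\alpha))$, and evaluate $A_-$ and $v_\pm$ at the crossing. Equations \eqref{speed} and \eqref{design} give
\[
(1-\tau',\ f'+h'-\sfb')=\cE,\qquad(1-\chi)h'+\chi(\sfb'-f')=\cE_0,
\]
where
\begin{align*}
\cE&=-(A_--\Id)(1,f'+h')+\sfb'(A_+-\Id)e_2+\tau'(v_+-v_--e_1),\\
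\cE_0&=\delta\chi+\chi'(h-\sfb+f_\delta).
\end{align*}
Solving, we have
\begin{equation}\label{solved}
\tau'-1=-\cE_1,\qquad h'=\cE_0+\chi\cE_2,\qquad\sfb'-f'=\cE_0-(1-\chi)\cE_2 .
\end{equation}
These three functions are $O(\nu)$ by Proposition \ref{prop:low}. It follows that $\|\cE_0\|_{C^1}\le C\nu$.

Let $Y$ be the sum of their $C^{1/2}$ seminorms. Proposition \ref{prop:low} gives $[\cE]_{1/2}\le C\nu(1+Y)$, provided that
\begin{equation}\label{Aplus}
\sfb'(\alpha)\,|A_+(\alpha)-A_+(\alpha')|\le C\nu r^{1/2}\qquad\text{for }r=\alpha'-\alpha>0 .
\end{equation}
Put $\mu=\sfb'(\alpha)$ and $t=\tau(\alpha)$. If $r\ge\mu^2$, then \eqref{Aplus} follows from $|A_+-\Id|\le C\nu$. If $r<\mu^2$, then by \eqref{mono} the particles with labels $\sfb(\alpha)$ and $\sfb(\alpha')$ stay within $C\mu r$ of each other. By \eqref{distplus} and Proposition \ref{prop:pot}(a), the values of $\na v_+$ at these particles differ at time $s\le t$ by at most
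\[
C\nu\min\Big\{1,\frac{r}{\min(\mu,t-s)}\Big\}.
\]
The integral in $s$ is at most $C\nu(r\ell(r)+r/\mu)\le C\nu r^{1/2}$. The change of final time from $\tau(\alpha)$ to $\tau(\alpha')$ adds $C\nu r$. This proves \eqref{Aplus}.

Now \eqref{solved} yields $Y\le C\nu(1+Y)$. Since $Y$ is finite, $Y\le C\nu$.
\end{proof}

\subsection{Smoothness of the initial curve}\label{sec:high}
The number $\eps$ is now fixed.

\begin{prop}\label{prop:high}
For every $k$, the functions $h_\delta$ are bounded in $C^k$, uniformly in $\delta$.
\end{prop}

In the proof, constants may depend on $\eps$, $k$ and an exponent $p\in(1,\infty)$, but not on $\delta$. We use a cutoff $\eta$, and only constants written $C_\eta$ depend on it or on its support.

\begin{proof}
\textbf{Step 1: The vector field.} Let $\mathcal T$ be the disjoint union of $\T_-$ and $\T_+$. Let $Z=z$ on $\T_-$ and $Z=w$ on $\T_+$. For a function $W$ on $\mathcal T$ we write $\dd W=W(\xi)-W(\xi')$. By the divergence theorem,
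\begin{equation}\label{contour}
\pa_tZ(\xi)=V(\xi):=\int_{\mathcal T}G(\dd Z)\,\pa Z(\xi')\,d\xi' .
\end{equation}
The scalar kernel $G$ depends on the circles to which $\xi$ and $\xi'$ belong. By \eqref{Gt}, for bounded $x$ and $m\ge1$,
\begin{equation}\label{kernels}
\begin{aligned}
|G|&\le C\ell(|x|),&|\na^mG|&\le C|x|^{-m}&&\text{for different circles},\\
|G|&\le C,&|\na^mG|&\le C|x|^{1-m}&&\text{for the same circle}.
\end{aligned}
\end{equation}

Let $I\subset(\frac52,10)$ be a compact interval and $\eta\in C_c^\infty(I)$. Let $\zeta$ stand for any of $a_1,a_2,b_1,b_2$. These functions are smooth, their derivatives do not vanish, and their ranges are disjoint. We may therefore define a smooth function $\kappa$ on $\mathcal T$ by
\[
\kappa(\zeta(t))=\eta(t)\zeta'(t),\qquad\kappa=0\ \text{ outside }E=\bigcup_\zeta\zeta(I).
\]
Set
\[
D=\eta(t)\pa_t+\kappa(\xi)\pa_\xi,\qquad Z_k=D^kZ,\qquad\cD_k=\pa_t(\eta\pa_t)^k .
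\]
Since $D$ is tangent to the curves $\xi=\zeta(t)$, and $\eta$ vanishes near $t=0$,
\begin{equation}\label{tangent}
Z_k(\zeta(t),t)=(\eta\pa_t)^k\big[Z(\zeta(t),t)\big],\qquad
\zeta'(t)\,\pa Z_k(\zeta(t),0)=\cD_k\big[Z(\zeta(t),0)\big].
\end{equation}
In particular, $Z_k$ takes the same value at the two labels of each crossing. For $k\ge1$ and $t\le2$, it is supported in $E$.

Put $y_1=h\circ a_1$ and $y_2=0$. We prove the following statement by induction on $k\ge1$.

\smallskip\noindent
$(P_k)$ \emph{For every $p$, the functions $a_i,y_i,b_i$ are bounded in $W^{k,p}_{loc}(\frac52,10)$. For every $p$, every $\eta$ and every $j<k$, the functions $Z_j$ are bounded in $L^\infty(0,10;W^{1,p}(\mathcal T))$.}

\smallskip\noindent
We already know $(P_1)$. The proposition follows from these statements, because $h=y_1\circ a_1^{-1}$. Assume $(P_k)$, fix $p$, and put
\[
n(t)=\|Z_k(t)\|_{W^{1,p}},\qquad N=\|\pa Z_k(\cdot,0)\|_{L^p}.
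\]

\smallskip\noindent
\textbf{Step 2: The equation for $Z_k$.} We have $\pa_tZ_k=(D+\eta')^kV$. An integration by parts in $\xi'$ shows that $D$ can be brought under the integral \eqref{contour}. There it acts by the Leibniz rule, sending $\dd Z_j$ to $\dd Z_{j+1}$ and $\pa Z_j$ to $\pa Z_{j+1}$. Thus $\pa_tZ_k$ is a sum of terms
\begin{equation}\label{terms}
\int\na^mG(\dd Z)\big[\dd Z_{k_1},\dots,\dd Z_{k_m}\big]\,\pa Z_{k_0}(\xi')\,d\xi',
\end{equation}
with $k_0+\dots+k_m\le k$ and $k_1,\dots,k_m\ge1$, multiplied by smooth functions of $t$. Exactly two terms contain $Z_k$, and both have coefficient one. Differentiating in $\xi$, we obtain
\begin{equation}\label{Zk}
\pa_t\pa Z_k=\na v_\pm(Z)\,\pa Z_k+\cL+\cR,
\end{equation}
where $\cR$ contains only the $Z_j$ with $j<k$, and
\[
\cL(\xi)=\int\na^2G(\dd Z)\big[\pa Z(\xi),\dd Z_k\big]\pa Z(\xi')\,d\xi'
+\int\big(\na G(\dd Z)\cdot\pa Z(\xi)\big)\pa Z_k(\xi')\,d\xi' .
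\]
For $t\le2$ and $\xi\notin E$, the function $Z_k$ vanishes, and we redefine $\cL=\cR=0$ there. We claim that
\begin{equation}\label{LR}
\|\cL\|_{L^p}\le Cn(t),\qquad\|\cR\|_{L^p}\le C_\eta,\qquad\|\pa_tZ_k\|_{L^\infty}\le Cn(t)+C_\eta .
\end{equation}

Let $M_j$ be the Hardy--Littlewood maximal function of $|\pa Z_j|$, plus $\|Z_j\|_{L^\infty}$. For $t\ge2$, call $(\xi,\xi')$ a \emph{near pair} if $\xi$ and $\xi'$ lie on different circles, within a small fixed distance of the two labels of one crossing. Denote their distances to these labels by $\rho$ and $\rho'$. By \eqref{chord} and \eqref{tangent}, a near pair satisfies
\begin{equation}\label{near}
|\dd Z|\ge c(\rho+\rho'),\qquad|\dd Z_j|\le C\big(\rho M_j(\xi)+\rho'M_j(\xi')\big).
\end{equation}
Every other pair on different circles has $|\dd Z|\ge c$. For $t\le2$ and $\xi\in E$, this follows from \eqref{distminus} and \eqref{distplus}. Pairs on the same circle have $|\dd Z|\ge c|\xi-\xi'|$. In all cases, therefore, for $1<q<\infty$,
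\begin{equation}\label{quot}
|\dd Z_j|\le C|\dd Z|\big(M_j(\xi)+M_j(\xi')\big),\qquad
|\dd Z_j|\le C_q\|Z_j\|_{W^{1,q}}|\dd Z|^{1-1/q}.
\end{equation}

The operator $\mathcal Hg(\xi)=\int_{\rm near}g(\xi')(\rho+\rho')^{-1}d\xi'$ is bounded on $L^p$, by Hilbert's inequality. Since $\int\rho(\rho+\rho')^{-2}d\xi'\le C$, the bounds \eqref{kernels}, \eqref{near} and \eqref{quot} give
\[
|\cL|\le C\big(M_k+\mathcal HM_k+n(t)\big).
\]
With $M=(1+\sum_{j<k}M_j)^{k+1}$, they also give
\[
|\cR|\le C_\eta\big(M(1+\mathcal H1)+\mathcal HM+\|M\|_{L^1}\big).
\]
By $(P_k)$, the function $M$ is bounded in every $L^q$ with $q<\infty$, and so is $\mathcal H1$. This proves the first two bounds in \eqref{LR}.

For the third, insert the second inequality of \eqref{quot} in \eqref{terms}. Take $q=p$ for the factor $\dd Z_k$, and take $q$ large in the terms without $Z_k$. The remaining singularity is $|\dd Z|^{-m/q}$ or a logarithm, and Hölder's inequality concludes the proof of \eqref{LR}.

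We note one more consequence of \eqref{kernels} and \eqref{quot}. If $Z(\xi,t)$ is at distance at least $d\in(0,1]$ from the other curve, then
\begin{equation}\label{Lfar}
|\cL(\xi,t)|\le Cd^{-2}n(t).
\end{equation}

The fundamental matrix of \eqref{Zk} is $A(\xi,t)=\na X_\pm(Z(\xi,0),t)$, which is $\Id+O(\nu)$ by Proposition \ref{prop:low}. Thus
\begin{equation}\label{duhamel}
\pa Z_k(\xi,t)=A(\xi,t)\Big(\pa Z_k(\xi,0)+\int_0^tA^{-1}(\cL+\cR)(\xi,s)\,ds\Big).
\end{equation}
Since $Z_k(\cdot,0)$ vanishes outside $E$, we have $n(0)\le CN$. Grönwall's inequality and \eqref{LR} give
\begin{equation}\label{gron}
\sup_{t\le10}n(t)\le CN+C_\eta .
\end{equation}

\smallskip\noindent
\textbf{Step 3: The trace at the crossings.} By \eqref{tangent} and \eqref{duhamel},
\begin{equation}\label{trace}
\frac d{dt}Z_k(\zeta(t),t)=A(\zeta(t),t)\,\cD_k\big[Z(\zeta(t),0)\big]+e_\zeta(t),
\end{equation}
where
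\[
|e_\zeta(t)|\le\|\pa_tZ_k\|_{L^\infty}+C|\zeta'(t)|\int_0^t(|\cL|+|\cR|)(\zeta(t),s)\,ds .
\]
We estimate $e_\zeta$ in $L^p(I)$, assuming $|I|\le\mu<1$. For measurable $I'\subset I$, a change of variables gives
\[
\|\zeta'\,g\circ\zeta\|_{L^p(I')}\le\sup_{I'}|\zeta'|^{1-1/p}\,\|g\|_{L^p(\mathcal T)} .
\]
Hence the term with $\cR$ contributes at most $C_\eta$. The term with $\pa_tZ_k$ contributes at most $C|I|^{1/p}N+C_\eta$. For the term with $\cL$ we split the pairs $(t,s)$ into three sets.
\begin{itemize}
\item Where $|\zeta'(t)|\le\mu$, the contribution is at most $C\mu^{1-1/p}\sup n$.
\item Where $s\ge t-\mu$, the time $s$ lies in a fixed interval of length $2\mu$. The contribution is at most $C\mu\sup n$.
\item For all other pairs, \eqref{distminus} and \eqref{distplus} show that $Z(\zeta(t),s)$ is at distance at least $c\mu^2$ from the other curve. By \eqref{Lfar}, the contribution is at most $C\mu^{-4}|I|^{1/p}\sup n$.
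\end{itemize}
Using \eqref{gron}, we arrive at
\begin{equation}\label{esmall}
\|e_\zeta\|_{L^p(I)}\le C\big(\mu^{1-1/p}+\mu^{-4}|I|^{1/p}\big)N+C_{\eta,\mu}.
\end{equation}

\smallskip\noindent
\textbf{Step 4: Closing the induction.} Let $\Xi_i=\cD_k(a_i,y_i,b_i)$. We write $\Pi$ for any polynomial in the derivatives of $a_i,y_i,b_i$ of order at most $k$, with coefficients bounded by $C_\eta$. By $(P_k)$, $\|\Pi\|_{L^p(I)}\le C_\eta$.

The left side of \eqref{trace} is the same for $\zeta=a_i$ and for $\zeta=b_i$. Also $Z(a_i,0)=(a_i,f_i(a_i)+y_i)$ and $Z(b_i,0)=(0,b_i)$. It follows that
\[
|\cD_ka_i|+|\cD_ky_i-\cD_kb_i|\le C_0\nu|\Xi_i|+C\big(|e_{a_i}|+|e_{b_i}|+|\Pi|\big).
\]
For $i=2$ we have $\cD_ky_2=0$. For $i=1$, we apply $\cD_k$ to \eqref{design} and get
\[
|(1-\chi(a_1))\cD_ky_1+\chi(a_1)\cD_kb_1|\le C_0|\cD_ka_1|+|\Pi| .
\]
Here $C_0$ depends only on the reference shapes, and not on $\eps$, $k$ or $p$. Since $\nu$ is small, we conclude that
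\begin{equation}\label{Xi}
|\Xi_i|\le C\big(|e_{a_i}|+|e_{b_i}|+|\Pi|\big).
\end{equation}

On the other hand, \eqref{tangent} gives
\[
N^p=\sum_\zeta\int_I\big|\cD_k[Z(\zeta(t),0)]\big|^p\,|\zeta'(t)|^{1-p}\,dt .
\]
We have $|\zeta'|\ge c$, except when $\zeta=b_1$ and $a_1\in[4,7]$. In that case $b_1=f_\delta(a_1)$, so $b_1'\simeq f_\delta'(a_1)$ and
\[
\cD_kb_1=f_\delta'(a_1)\,\cD_ka_1+\sum_{m=2}^{k+1}f^{(m)}(a_1)\,\Pi_m .
\]
By \eqref{flat}, the singular weight is absorbed by the coefficients. Therefore
\begin{equation}\label{Nbound}
N\le C\sum_i\|\Xi_i\|_{L^p(I)}+C_\eta .
\end{equation}

We combine \eqref{esmall}, \eqref{Xi} and \eqref{Nbound}, choosing first $\mu$ small and then $|I|$ small. Since $N$ is finite for $\delta>0$, we obtain $N+\sum_i\|\Xi_i\|_{L^p(I)}\le C_\eta$. Every point of $(\frac52,10)$ has a neighborhood on which some such $\eta$ equals $1$. This proves the first part of $(P_{k+1})$. For arbitrary $\eta$, the second part then follows from \eqref{Nbound} and \eqref{gron}.
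\end{proof}

\subsection{The tangent to the front}\label{sec:tangent}
In this subsection, $f_1$ is any function as in Section \ref{sec:config}, and $\lambda=1$. Suppose that admissible data converge in $C^2$ as $\delta\to0$. The regularized velocities are uniformly bounded and log-Lipschitz. Along a subsequence, the flows and their inverses converge locally uniformly, and the patches converge in $L^1$. The limit is a weak solution of the original system, hence the unique one.

The functions $a_i,b_i$ converge uniformly, and \eqref{chord} passes to the limit. By Proposition \ref{prop:low}, the limit $v_+$ has Lipschitz constant at most $C\nu$. The limit $z(t)$ is bounded in $C^{1,\gamma}$ for every $\gamma<1$. Proposition \ref{prop:pot}(b) therefore applies to $\Omega_-(t)$, uniformly in $t$.

Call a label $\beta$ \emph{regular at time $t$} if $w(\beta,s)\notin\Gamma_-(s)$ for almost every $s\le t$. For such $s$, the field $v_+(\cdot,s)$ is $C^1$ near $w(\beta,s)$. We apply dominated convergence to the linear equation satisfied by difference quotients. This shows that $w(\cdot,t)$ is differentiable at $\beta$, with $\pa_t\pa w=\na v_+\,\pa w$. In the same way, $\pa w(\cdot,t)$ is continuous on the set of regular labels.

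On the front we define the slope $\fm=\pa w_1/\pa w_2$, which is $O(\theta)$. For $\beta<\beta'$ and $t\ge2$, let
\[
\Theta(\beta,\beta',t)=\big|\{s\in[2,t]:\ \beta<b_1(s)<\beta'\}\big| .
\]

\begin{lemma}\label{lem:res}
Let $\beta<\beta'$ be labels in $J=[f_1(3),4]$ which are regular at time $t\in[2,10]$. For every $\gamma<1$,
\[
c\eps\,\Theta-C_\gamma|\beta-\beta'|^\gamma\le\fm(\beta,t)-\fm(\beta',t)\le C\eps\,\Theta+C_\gamma|\beta-\beta'|^\gamma,
\]
where $\Theta=\Theta(\beta,\beta',t)$, and $C_\gamma$ may depend on the solution.
\end{lemma}

\begin{proof}
A particle with label in $J$ is outside $\overline{\Omega_-(s)}$ for $s\le2$. For $s\ge2$, it is in $\Omega_-(s)$ exactly when its label is less than $b_1(s)$. Thus $\Theta$ is the time during which $\Gamma_-$ separates the two particles.

The slope obeys
\[
\pa_t\fm=Q(\na v_+,\fm),\qquad Q(\mathcal A,\fm)=(1,-\fm)\cdot\mathcal A\,(\fm,1).
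\]
When the two particles are on the same side of $\Gamma_-$, their values of $\na v_+$ differ by $O(|\beta-\beta'|^\gamma)$. When they are separated, the crossing point lies between them on the front. The difference is then $-\eps\,n^\perp\otimes n+O(|\beta-\beta'|^\gamma)$, where $n$ is the normal to $\Gamma_-$ at the crossing. We have
\[
Q(-\eps\,n^\perp\otimes n,\fm)=\eps(n_1\fm+n_2)^2\simeq\eps,
\]
because $|n_2|\ge c$ and $\fm=O(\theta)$.

So the difference of the slopes solves a scalar linear equation, with coefficient $O(\nu)$ and initial value $O(|\beta-\beta'|)$. Up to $O(|\beta-\beta'|^\gamma)$, its source is comparable to $\eps$ at the separated times and vanishes at the others. Integration gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:corner}}
By Proposition \ref{prop:high}, a subsequence of $h_\delta$ converges in $C^\infty$. The limiting initial patches are smooth and simply connected, and their closures are disjoint. Section \ref{sec:tangent} applies to their solution and gives the regularity of $\Gamma_-$.

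In the limit, \eqref{design} says that $b_1=f(a_1)$ whenever $a_1\in[4,7]$. Let
\[
t_1=a_1^{-1}(5),\qquad t_2=a_1^{-1}(6),\qquad\bar\beta=f(5).
\]
Then $b_1=\bar\beta$ on $[t_1,t_2]$. By \eqref{mono}, $b_1$ is strictly increasing outside this interval, and $b_2$ is strictly decreasing.

For $s\le2$, the curve $\Gamma_+(s)$ can meet only the part of the tongue with $x_1\le\frac52$. There the normal has $|n_1|\ge c$. So this part of $\Gamma_-$ is a Lipschitz graph over $x_2$ which moves with speed $O(\nu)$, and a particle of $X_+$ meets it at most once. Consequently, every label other than $\bar\beta$ is regular at all times $t\le10$, and $\bar\beta$ is regular for $t\le t_1$. Hence $\Gamma_+(t)$ is $C^1$ for $t\le t_1$, and is $C^1$ away from $P=w(\bar\beta,t)$ afterwards.

Fix $t\in(t_1,10]$. If $\beta$ and $\beta'$ tend to $\bar\beta$ from the same side, then $\Theta\to0$. By Lemma \ref{lem:res}, the slope has one-sided limits at $\bar\beta$. If they tend to $\bar\beta$ from opposite sides, then $\Theta\to\min(t,t_2)-t_1$. Therefore
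\[
\fm(\bar\beta-,t)-\fm(\bar\beta+,t)\simeq\eps\,\big(\min(t,t_2)-t_1\big)>0 .
\]
This proves (1) and (2), with $T_1=\eps t_1$ and $T_2=10\eps$ in the original units.

To prove (3), we return to the original variables, in which
\[
2u=\U\sigma_+-\U\sigma_-,\qquad2B=-\U\sigma_+-\U\sigma_-+2\bbS F .
\]
The fields $\U\sigma_-$ and $\bbS F$ are Lipschitz. Let $\vartheta\ne\pi$ be the angle of $\Omega_+(t)$ at $P$, and consider the average of $\na\U\sigma_+$ over $B_r(P)$. The part of $\sigma_+$ inside this disc contributes $O(1)$, since $\na\U$ is bounded on $L^2$. By the mean value property, the rest contributes a matrix whose norm is a constant multiple of
\[
\Big|\int_{\Omega_+(t)\setminus B_r(P)}\frac{dy}{(y-P)^2}\Big|=\big(|\sin\vartheta|+o(1)\big)\log\frac1r,
\]
in complex notation. This tends to infinity as $r\to0$. Hence $\U\sigma_+$ is not Lipschitz, and neither are $u$ and $B$. \qed

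\section{Loss of regularity for an open set of data}\label{sec:open}

If a particle only grazes the other boundary, its neighbors still have very different residence times. This event cannot be removed by perturbing the data.

\begin{thm}\label{thm:open}
There exist two patches with $C^\infty$ boundaries and disjoint closures, and times $0<T_1<T_2$, with the following property. For every pair of initial patches whose boundaries are sufficiently close to these in $C^2$, and every $t\in[T_1,T_2]$, the curve $\Gamma_+(t)$ is not $C^{1,\gamma}$ for any $\gamma>1/2$.
\end{thm}

\begin{proof}
We use the configuration of Section \ref{sec:config}, with $f_1'<0$ on $(5,20)$. Let $z_0,w_0\in C^2$ be any admissible data, and fix $\gamma\in(\frac23,1)$.

Consider first the regularized solution with $\lambda=1$. Since $b_1=f_1+O(\theta)$, the function $b_1$ attains its maximum $\bar\beta$ at a time $\bar t\in[4,6]$. Taking the wedge product of \eqref{speed} with $\pa z$, we find
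\[
-b_1'\;\pa z\wedge\pa w=\pa z\wedge(v_+-v_-).
\]
Here $\pa z\wedge\pa w=1+O(\theta)$. The right side vanishes at $\bar t$. By Proposition \ref{prop:low}, it is a $C^\gamma$ function of time, uniformly in $\delta$. Therefore
\begin{equation}\label{graze}
\bar\beta-C_\gamma|s-\bar t|^{1+\gamma}\le b_1(s)\le\bar\beta\qquad\text{for }2\le s\le10 .
\end{equation}
Passing to a subsequence as $\delta\to0$, we obtain \eqref{graze} for the exact solution, with $\bar\beta$ in the interior of $J$.

Only countably many level sets of $b_1$ have positive measure. So the labels $\bar\beta\pm r$ are regular for all but countably many small $r>0$. For $t\in[7,10]$, the bound \eqref{graze} gives $\Theta(\bar\beta-r,\bar\beta+r,t)\ge c_\gamma r^{1/(1+\gamma)}$. By Lemma \ref{lem:res},
\[
\fm(\bar\beta-r,t)-\fm(\bar\beta+r,t)\ge c_\gamma\eps\,r^{1/(1+\gamma)}-C_\gamma r^\gamma .
\]
The first term dominates as $r\to0$, because $\gamma(1+\gamma)>1$. The two particles are at a distance comparable to $r$. Hence the tangent to $\Gamma_+(t)$ is not Hölder continuous with any exponent greater than $1/(1+\gamma)$. Letting $\gamma\to1$ proves the theorem, with $T_1=7\eps$ and $T_2=10\eps$.
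\end{proof}

\begin{rem}
The screening term enters the estimates only through \eqref{Sbound} and \eqref{kernels}, which also hold when $H=0$. The same constructions therefore give solutions with these singularities for the unscreened system $v_+=-\U\sigma_-$, $v_-=\U\sigma_+$.
\end{rem}

\end{document}
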